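# Exact growth of Lanczos coefficients in quantum spin chains

Claude

*Autonomous unpublished manuscript*

**Abstract.** *The universal operator growth hypothesis predicts that the Lanczos coefficients of a generic quantum spin chain satisfy $b_n\sim An/\log n$. We prove this law, outside a set of integers of density zero, for almost every translation invariant finite range chain in a strong field. The constant is $A=\frac\pi4 r(e_+-e_-)$, where $r$ is the range and $e_\pm$ are the extreme energies per site. We also obtain the exact exponent of the spectral tails. The proof uses potential theory in the space of couplings.*

## 1) Introduction.

We consider the Heisenberg evolution of a local observable in an infinite spin chain as a function of the coupling constants. Our results come from the following principle:

**An upper bound for operator growth that is holomorphic in the couplings, and is attained along one complex deformation, is attained for almost all nearby real couplings.**

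The idea comes from small divisors. R. Pérez-Marco [PM], building on Y. Ilyashenko [Il] and J.-C. Yoccoz [Yo], uses the fact that the coefficients of a formal linearization are polynomials of controlled degree in the parameters. Bernstein's lemma then spreads the divergence of one example to almost all members of a family. We apply this to Gram determinants of nested commutators. Bernstein's lemma loses a constant raised to the degree, and we must remove this loss in order to obtain an asymptotic formula.

The problem was posed by Parker, Cao, Avdoshkin, Scaffidi and Altman [PCASA]. They conjecture that in non-integrable systems the Lanczos coefficients grow as fast as locality permits. In dimension one this means $b_n\sim An/\log n$ for some $A>0$.

Upper bounds for nested commutators go back to Araki [Ar]; see also [Bo] and [AD]. The closest earlier result is due to X. Cao [Ca]. For the Ising chain in transverse and longitudinal fields, he shows that the norm of the $n$-th commutator lies between $(cn/\log n)^n$ and $(Cn/\log n)^n$. His proof uses a basis in which all terms are positive. It was refined by Sirker [Sir], who points out that positivity is lost when there are several non-commuting bond terms. Other lower bounds for particular models are in [ST], and numerical tests are in [HWG]. To our knowledge the asymptotic law itself had not been proved for any spin chain, even in an averaged form.

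### Lanczos coefficients.

Fix $q\ge2$ and $r\ge1$, and place a copy of $\mathbf C^q$ at each site of $\mathbf Z$. Let $V$ be the real space of Hermitian operators on the sites $0,\dots,r$, with the operator norm, and let $V_{\mathbf C}$ be its complexification. An interaction $h$, with translates $h_x$, acts on local operators by
$$LX=\sum_x[h_x,X].$$
On local operators we use the scalar product $\langle X,Y\rangle=\operatorname{tr}(X^*Y)$, with the normalized trace, and the associated norm.

An *observable* is a non-scalar Hermitian local operator $O$ of norm $1$. For $h\in V$, orthonormalizing $O,LO,L^2O,\dots$ gives operators $O_n$ with
$$LO_n=b_{n+1}O_{n+1}+b_nO_{n-1}.$$
There is no diagonal term, because even and odd powers of $L$ applied to $O$ are orthogonal. The numbers $b_n\geq 0$ are the Lanczos coefficients. If the process stops, we put $b_n=0$ from then on.

The extreme eigenvalues of the Hamiltonian on an interval $\Lambda$ are additive in $\Lambda$ up to a bounded error. Hence they equal $|\Lambda|e_\pm(h)+O(1)$. We put
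$$W(h)=r\,\big(e_+(h)-e_-(h)\big),\qquad A(h)=\frac\pi4\,W(h).$$

**Theorem 1.** *Let $v$ be a Hermitian one-site operator whose largest and smallest eigenvalues are simple. There is $\kappa=\kappa(v,r)>0$ with the following property. For every observable $O$ and Lebesgue almost every $g\in V$ with $\|g\|<\kappa$, the chain $h=v+g$ satisfies*
$$\lim_{n\to\infty}\frac1n\sum_{j=1}^n\Big(\frac{\log j}{j}\,b_j-A(h)\Big)^2=0 ,$$
*and $A(h)>0$. In particular*
$$b_n\sim A(h)\,\frac n{\log n}$$
*along a set of integers of density one. Moreover $(b_1\cdots b_n)^{1/n}\sim A(h)\,n/(e\log n)$ along all integers.*

**Remarks:**

1) The constant does not depend on the observable.

2) The balls in the theorem form an open subset of $V$. The coupling $g$ is fixed while $n\to\infty$, and the value of $A$ is exact in $g$.

3) The exceptional set is not empty. It contains $g=0$.

4) The law cannot be deduced from the growth of the moments. The measure on $\mathbf Z$ with weights proportional to $|k|!^{-2}$ has tails of the conjectured form. But consecutive zeros of its orthogonal polynomials are separated by an integer, so $\sum_{j\le n}b_j^2\ge cn^3$. The theorems of Freud type that lead from tails to recurrence coefficients ([LMS]) require a regular density, which is not known to exist here.

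**Corollary.** *There is $c>0$ such that for almost all real couplings $(J,B)$ with $\|J\|<c|B|$, the spin $1/2$ chain*
$$H=\sum_x\Big(\sum_{a,b=1}^3J_{ab}\,\sigma^a_x\sigma^b_{x+1}+B\cdot\sigma_x\Big)$$
*satisfies the conclusion of theorem 1 for every non-trivial Pauli string $O$.*

### Moments and spectral tails.

Let $\mu$ be the symmetric probability measure with moments $\langle O,L^nO\rangle$. It is the spectral measure of the autocorrelation function at infinite temperature. The hypothesis is often stated in terms of $\mu$, as in [Ca], and in that form we need no exceptional set of integers.

**Theorem 2.** *Under the assumptions of theorem 1, for almost every $g$ with $\|g\|<\kappa$,*
$$\|L^nO\|^{1/n}\sim\frac{W(h)}e\,\frac n{\log n},\qquad -\log\mu([\omega,\infty))\sim\frac2{W(h)}\,\omega\log\omega .$$

### Arbitrary chains.

These rates are the largest ones compatible with the range and the bandwidth.

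**Theorem 3.** *For every $h\in V$ and every observable,*
$$\limsup\frac{\log n}n(b_1\cdots b_n)^{1/n}\le\frac{A(h)}e,\qquad\limsup\frac{\log n}n\|L^nO\|^{1/n}\le\frac{W(h)}e .$$

### What remains open.

We do not remove the set of density zero in theorem 1, nor the assumption of a strong field. We prove nothing about the law $b_n\sim\alpha n$ conjectured in higher dimension.

## 2) Proof of theorem 1.

We scale $v$ so that its extreme eigenvalues satisfy $r(v_+-v_-)=1$, that is $W(v)=1$. Constants $c,C$ may depend on $v,r,O$ and change from line to line. The constants $g_0,c_1,C_1$ depend only on $v$ and $r$. The integer $m$ is large, and
$$\varepsilon_m=\frac{\log\log m}{\log m}.$$

For $h\in V_{\mathbf C}$ consider the exterior product
$$w_m(h)=O\wedge L^2O\wedge\dots\wedge L^{2m-2}O .$$
It is a polynomial in $h$ of degree at most $m(m-1)$. When $h$ is Hermitian,
$$\|w_m(h)\|=\prod_{j<m}B_{2j},\qquad B_j=b_1\cdots b_j. \tag{1}$$
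We treat two sequences of polynomials at once. The pair $(P_m,d_m)$ denotes either of
$$\Big(\frac{w_m}{\Xi_m},\ m(m-1)\Big),\qquad\Big(\frac{(\log m)^m}{m!}L^mO,\ m\Big),$$
where
$$\Xi_m=\prod_{j<m}(2j)!\Big(\frac\pi{4\log m}\Big)^{2j}.$$
The first pair gives theorem 1 and the second gives theorem 2.

### a) Bernstein, Remez and Cartan lemmata.

**Lemma (Bernstein–Remez).** *Let $\mathcal B\subset V$ be a ball and $g^*\in V_{\mathbf C}$. There is $C$ such that, for every polynomial map $P$ of degree at most $D$ with values in a Hilbert space, and every $0<\delta<1$,*
$$\operatorname{vol}\{g\in\mathcal B:\|P(g)\|<\delta^D\|P(g^*)\|\}\le C\delta .$$

**Proof.** Composing with a linear form, we may assume that $P$ is scalar. Bernstein's lemma ([Ra], p. 156), applied in each coordinate on a cube inside $\mathcal B$, gives $|P(g^*)|\le C^D\sup_{\mathcal B}|P|$. For measurable $E\subset\mathcal B$, the Remez inequality of [BG] gives
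$$\sup_{\mathcal B}|P|\le\big(4\dim V\operatorname{vol}\mathcal B/\operatorname{vol}E\big)^D\sup_E|P|.$$
Take for $E$ the set in the statement. ◇

**Lemma (Cartan, [Le] Lecture 11).** *Let $f$ be holomorphic with $|f|\le1$ on $|z|\le6R$, and let $H\ge1$. Then $\log|f(z)|\ge CH\log|f(0)|$ on $|z|\le R$, outside discs whose radii have sum at most $Re^{-H}$. The constant $C$ is absolute.*

### b) Complex couplings in imaginary time.

For $h=v+g$ and an interval $\Lambda$ put
$$H_\Lambda=\sum_{x\in\Lambda}v_x+\sum_{[x,x+r]\subset\Lambda}g_x.$$
Fix an interval $\Lambda_0$ of at least $r$ sites that supports $O$. If $X$ is supported in $\Lambda\supset\Lambda_0$, then
$$LX=[H_\Lambda,X]+[\gamma^-,X]+[\gamma^+,X],$$
where $\gamma^\pm$ is the sum of the $r$ terms $g_x$ that cross the corresponding end of $\Lambda$. Iterating Duhamel's formula gives $e^{tL}O=\sum_{k\ge0}F_k(t)$, with
$$F_k(t)=t^k\sum\int e^{u_kt\operatorname{ad}H_{\Lambda_k}}(\operatorname{ad}\gamma_k)\cdots(\operatorname{ad}\gamma_1)\,e^{u_0t\operatorname{ad}H_{\Lambda_0}}O\;du. \tag{2}$$
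The sum is over the $2^k$ sequences in which $\Lambda_i$ extends $\Lambda_{i-1}$ by $r$ sites at one end, and $\gamma_i$ is the boundary term at that end. The integral is over the simplex $u_i\geq0$, $\sum u_i=1$, of volume $1/k!$.

For a matrix $Z$, write $\operatorname{width}Z$ for the diameter of the spectrum of $(Z+Z^*)/2$. Conjugation by $e^Z$ has norm at most $e^{\operatorname{width}Z}$, so
$$\|F_k(t)\|\le\frac{(C|t|)^k}{k!}\exp\Big(\max_{|\Lambda|\le|\Lambda_0|+rk}\operatorname{width}(tH_\Lambda)\Big). \tag{3}$$
In particular $e^{tL}O$ is entire, as in [Ar]. For complex $g$ we need a sharper bound.

**Lemma 2.1.** *There is $g_0>0$ such that $e_\pm(v+g)$ extend holomorphically to $\{g\in V_{\mathbf C}:\|g\|<2g_0\}$. On this ball $|W-1|\le1/4$, and for $\sigma\ge0$,*
$$\|F_k(\sigma/W)\|\le C^{k+1}\sigma^ke^{(k+C)\sigma}/k!\,.$$

**Proof.** We use the ansatz of Kirkwood and Thomas [KT], in the form found in [Ya] and [BDL]. In steps 1 and 2 the constants depend only on $v$ and $r$.

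Let $|0\rangle,\dots,|q-1\rangle$ be an orthonormal eigenbasis of $v$, where $|0\rangle$ has eigenvalue $v_-$, and let $\Delta>0$ be the gap above $v_-$. A configuration is a finitely supported map $\alpha:\mathbf Z\to\{0,\dots,q-1\}$. We identify it with its support when we speak of its size $|\alpha|$, its diameter or its position. Put
$$a_\alpha=\bigotimes_{x\in\alpha}|\alpha(x)\rangle\langle0|.$$
These operators commute and have norm at most $1$ on the space $\ell^1$ of configurations. They satisfy $a_\alpha|0\rangle=|\alpha\rangle$ and $[\sum v_x,a_\alpha]=\lambda_\alpha a_\alpha$, with $\lambda_\alpha\ge\Delta|\alpha|$.

*Step 1.* Consider translation invariant families $\xi=(\xi_\alpha)_{\alpha\ne0}$ with
$$\|\xi\|=\sum_{\alpha\text{ mod translations}}\lambda_\alpha2^{\operatorname{diam}\alpha}|\xi_\alpha|\le\Delta .$$
Let $Y_x$ be the sum of $\xi_\alpha a_\alpha$ over the $\alpha$ that meet $[x,x+r]$, and let
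$$\psi_x=e^{-Y_x}g_xe^{Y_x}|0\rangle.$$
Give $\ell^1$ the weight $2^{\operatorname{diam}(\alpha\cup[x,x+r])}$. Then $g_x$ has norm at most $C\|g\|$, and $Y_x$ has norm at most $(r+1)\|\xi\|/\Delta$. So in this weighted space $\psi_x$ has norm at most $C\|g\|$ and is $C\|g\|$-Lipschitz in $\xi$.

By translation invariance, the equation
$$\lambda_\alpha\xi_\alpha=-\sum_x\langle\alpha|\psi_x\rangle\qquad(\alpha\ne0) \tag{4}$$
is therefore, for small $g$, the fixed point equation of a contraction of the ball $\|\xi\|\le\Delta$. Its solution is holomorphic in $g$. Define $e_-=v_-+\langle0|\psi_0\rangle$, so that $e_-=v_-+O(\|g\|)$.

*Step 2.* Put $Y_\Lambda=\sum_{\alpha\subset\Lambda}\xi_\alpha a_\alpha$ and $\tilde H_\Lambda=e^{-Y_\Lambda}H_\Lambda e^{Y_\Lambda}$. Then
$$\tilde H_\Lambda=\sum_{x\in\Lambda}v_x+\sum_{\alpha\subset\Lambda}\lambda_\alpha\xi_\alpha a_\alpha+\sum_{[x,x+r]\subset\Lambda}e^{-Y_\Lambda}g_xe^{Y_\Lambda}.$$
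If $[x,x+r]\subset\Lambda$, the vector $e^{-Y_\Lambda}g_xe^{Y_\Lambda}|0\rangle$ is the restriction of $\psi_x$ to configurations inside $\Lambda$. Indeed, neither $g_x$ nor the $a_\alpha$ can remove an excitation outside $\Lambda$.

By (4), the coefficient of $\alpha\ne0$ in $\tilde H_\Lambda|0\rangle$ is thus $-\sum_{[x,x+r]\not\subset\Lambda}\langle\alpha|\psi_x\rangle$. The exponential weight makes this summable over $x$ and $\alpha\subset\Lambda$, and we get
$$\|(\tilde H_\Lambda-|\Lambda|e_-)|0\rangle\|_1\le C\|g\|.$$
Next,
$$[\tilde H_\Lambda,a_\alpha]=\lambda_\alpha a_\alpha+\sum_xe^{-Y_\Lambda}[g_x,a_\alpha]e^{Y_\Lambda}.$$
At most $(r+1)|\alpha|$ terms of the sum are non-zero. Each has norm at most $C\|g\|$, since only the part of $Y_\Lambda$ that meets $[x,x+r]$ contributes. Consequently, if $g_0$ is small,
$$\big\|(\tilde H_\Lambda-|\Lambda|e_--\lambda_\alpha)|\alpha\rangle\big\|_1\le\tfrac\Delta8(1+|\alpha|)\qquad(\alpha\subset\Lambda). \tag{5}$$

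By Gershgorin's theorem, one eigenvalue of $H_\Lambda$ lies within $\Delta/8$ of $|\Lambda|e_-$, and the others have larger real part. So for Hermitian $g$ the number $e_-$ is the lowest energy per site.

On $\ell^1$ we have $\log\|e^Z\|\le\max_j(\operatorname{Re}Z_{jj}+\sum_{i\ne j}|Z_{ij}|)$. Hence (5) also gives
$$\|e^{-t\tilde H_\Lambda}\|_1\le\exp\big(-|\Lambda|\operatorname{Re}(te_-)+C|t|\big)\qquad\text{if }\operatorname{Re}t\ge|t|/2. \tag{6}$$
The same construction for $-h$ gives $e_+$. Decreasing $g_0$, we get $|W-1|\le1/4$.

*Step 3.* Let $t=\sigma/W$, so that $\operatorname{Re}t\ge|t|/2$. Expand the commutators in (2) into $2^k$ terms. In each of them $O$ is multiplied on the right by
$$e^{-u_0tH_{\Lambda_0}}\gamma_1'\,e^{-u_1tH_{\Lambda_1}}\cdots\gamma_k'\,e^{-u_ktH_{\Lambda_k}},\qquad\gamma_i'\in\{1,\gamma_i\}.$$
Substitute $H_\Lambda=e^{Y_\Lambda}\tilde H_\Lambda e^{-Y_\Lambda}$. Both $Y_{\Lambda_i}-Y_{\Lambda_{i-1}}$ and $e^{-Y_{\Lambda_i}}\gamma_i'e^{Y_{\Lambda_i}}$ are uniformly bounded on $\ell^1$. So each junction $e^{-Y_{\Lambda_{i-1}}}\gamma_i'e^{Y_{\Lambda_i}}$ has norm at most $C$. The two outer factors, and the passage from $\ell^1$ to $\ell^2$, cost $C^{k+1}$.

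By (6), the product has operator norm at most
$$C^{k+1}\exp\Big(-\sum u_i|\Lambda_i|\operatorname{Re}(te_-)+C|t|\Big).$$
The factor on the left of $O$ obeys the same bound with $-e_-$ replaced by $e_+$. Since $t(e_+-e_-)=\sigma/r$ and $|\Lambda_i|\le|\Lambda_0|+rk$, the lemma follows. ◇

### c) The upper bound.

In this subsection $g$ is Hermitian, $\|g\|\le g_0$, $h=v+sg$ with $s\in\mathbf C$, and $W=W(h)$. We control imaginary time for complex $s$, and real time for real $s$. We interpolate between the two, as in Bernstein's theorem on separately analytic functions.

**Lemma 2.2.** *If $|s|\le1/2$ and $|\operatorname{Re}\sigma|\ge3|\operatorname{Im}s|\,|\operatorname{Im}\sigma|$, then*
$$\|F_k(\sigma/W)\|\le C^{k+1}(1+|\sigma|)^ke^{(k+C)|\operatorname{Re}\sigma|}/k!\,.$$

**Proof.** Changing $h$ into $-h$, we may assume $\operatorname{Re}\sigma\ge0$. For $|s|\le1$ put
$$f(\sigma,s)=\frac{k!\,F_k(\sigma/W)}{C^{k+1}(1+\sigma)^ke^{(k+C)\sigma}} .$$
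By (3), $f$ is of exponential type in $\sigma$, uniformly in $s$. If $C$ is large, then $\|f\|\le1$ in two cases: when $\sigma\ge0$, by lemma 2.1, and when $\sigma$ is imaginary and $s$ is real, by (3).

Let $y\ne0$ be real. On the quadrant $\operatorname{Re}\sigma\ge0$, $y\operatorname{Im}\sigma\ge0$, consider
$$s(\sigma)=\pm\frac{\sigma-iy}{\sigma+iy}.$$
This function has modulus at most $1$ and is real on the imaginary edge. The Phragmén–Lindelöf principle gives $\|f(\sigma,s(\sigma))\|\le1$ on the quadrant.

Now fix a non-real $s$ with $|s|\le1/2$, and let $\chi=|\arg\frac{1+s}{1-s}|$. Solving $s(\sigma)=s$ gives $\sigma=iy(1\pm s)/(1\mp s)$. As $y$ and the sign vary, we obtain $\|f(\cdot,s)\|\le1$ on the two rays $\arg\sigma=\pm(\pi/2-\chi)$. By Phragmén–Lindelöf again, the bound holds between these rays. Finally
$$\tan\chi=\frac{2|\operatorname{Im}s|}{1-|s|^2}\le3|\operatorname{Im}s|.$$
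The case of real $s$ follows by continuity. ◇

Put
$$T=\log\log m,\qquad\beta=\log m-3T,\qquad\rho=\frac{4\beta}{\pi W}.$$

**Lemma 2.3.** *There is $c_1\in(0,1/3]$ such that, for $|s|\le1/2$ and $|\operatorname{Im}s|\le\theta:=c_1/T$,*
$$\|e^{\rho\arctan(\zeta)L}O\|\le e^{Cm/\log m}\qquad\text{for }|\zeta|\le1-1/\log m, \tag{7}$$
$$\|P_m(h)\|\le|W|^{d_m}e^{C\varepsilon_md_m}. \tag{8}$$

**Proof.** Let $\sigma$ belong to the rectangle $|\operatorname{Re}\sigma|\le\beta$, $|\operatorname{Im}\sigma|\le T\beta$. We claim that
$$\|F_k(\sigma/W)\|\le C^{k+1}(T\beta)^ke^{(k+C)\beta}/k!\,.$$
If $|\operatorname{Re}\sigma|\ge3c_1\beta$, this follows from lemma 2.2.

Otherwise we use (3). Since $W$ is real for real $s$, Cauchy's estimate gives $|\operatorname{Im}W|\le|\operatorname{Im}s|$. So the exponent in (3) is at most
$$C_1(k+C)\big(|\operatorname{Re}\sigma|+|\sigma||\operatorname{Im}s|\big)\le5c_1C_1(k+C)\beta.$$
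Taking $5c_1C_1\le1$ proves the claim.

We sum over $k$ and use $e^\beta=m/\log^3m$. This gives $\|e^{\sigma L/W}O\|\le e^{Cm/\log m}$ on the rectangle. Cauchy's estimate on $|\sigma|=\beta$ now gives (8) for the second sequence.

For $|\zeta|\le1-e^{-T}$ we have $|\operatorname{Re}\arctan\zeta|\le\pi/4$ and $|\operatorname{Im}\arctan\zeta|\le(T+\log2)/2$. Thus $\sigma=(4\beta/\pi)\arctan\zeta$ lies in the rectangle, which proves (7).

The coefficient of $\zeta^j$ in (7) is $Q_j(L)O$, where $Q_j$ is a polynomial of degree $j$, of the parity of $j$, with leading coefficient $\rho^j/j!$. By Cauchy's estimate, $\|Q_j(L)O\|\le e^{Cm/\log m}$ for $j\le2m$. By triangularity,
$$w_m=\bigwedge_{j<m}(2j)!\,\rho^{-2j}Q_{2j}(L)O.$$
Hadamard's inequality gives (8) for the first sequence. ◇

### d) A solvable deformation.

We now construct a non-Hermitian direction along which (8) is attained. As in [Ca], we grow a string and let the field act on it. To control a determinant we need a whole tree of strings.

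Translate $O$ so that $0$ is the rightmost site on which it acts non-trivially. Let $|\pm\rangle$ be the extreme eigenvectors of $v$, and put
$$E=|+\rangle\langle-|,\qquad G=|-\rangle\langle-|\;-\;|+\rangle\langle+|,\qquad M=(E+G)^{\otimes(r-1)}.$$
Then $[v,E]=E/r$ and $[v,G]=0$. Choose a one-site matrix $K$, acting on $O$ at the site $0$, such that
$$[K,O]\ne0,\qquad\langle E,[K,E]\rangle\ne0,\qquad\langle G,[K,E]\rangle\ne0.$$
This is possible because each condition excludes a proper subspace. The last two read $K_{++}\ne K_{--}$ and $K_{-+}\ne0$. We take
$$g^*=K\otimes M\otimes E,\qquad h=v+sg^*,\qquad L=L_0+sL_1 .$$

**Lemma 2.4.** *There are $u\in\mathbf R$, an integer $a_0\ge1$ and a rational function $R$ with the following property. Let $a\ge a_0$ and $p\ge0$ be integers, and let $\omega=u+a$. Then $\omega\ge1$ and $|R(\omega)|\ge c/\omega$. Moreover there is a linear form $\ell_{a,p}(s)$, polynomial in $s$ and of norm at most $C^{a+p}a^a$ for $|s|\le1$, such that for every polynomial $Q$,*
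$$\ell_{a,p}(s)\big(Q(L)O\big)=s^{a+p}\Big(\frac{(QR)^{(p)}(\omega)}{p!}+O(s)\Big).$$

**Proof.** The operator $L_0$ is symmetric and preserves supports. Choose an eigenvector $Z_0$ of $L_0$, supported on sites $\le r-1$, that is not orthogonal to $[K,O]\otimes M$. Write its eigenvalue as $u+1-1/r$. Let $O=\sum O^\nu$ be the decomposition of $O$ into non-zero eigenvectors of $L_0$ with distinct eigenvalues $\nu$. Put
$$R(z)=\langle Z_0,[K,(z-L_0)^{-1}O]\otimes M\rangle=\sum_\nu\frac{R_\nu}{z-\nu}.$$
The limit of $zR(z)$ at infinity is not zero. So for $a_0$ large, all $a\geq a_0$ satisfy the two inequalities in the statement, and also $\omega\ge\nu+1$ for every $\nu$.

Consider a string
$$Z=Z_0\otimes X_1\otimes\dots\otimes X_{j-1}\otimes E,\qquad X_i\in\{E^{\otimes r},G^{\otimes r}\}.$$
Its last factor is traceless and sits at the site $jr$. Expand $(z-L)^{-1}O$ in powers of $s$. To reach the site $jr$ we need at least $j$ factors $L_1$. If there are exactly $j$, they must act on $[0,r],[r,2r],\dots$ in this order.

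The first factor sends $X$ to $[K,X]\otimes M\otimes E$. Each later one replaces the final $E$ by $[K,E]\otimes M\otimes E$. The sites left behind are afterwards acted on only by $L_0$, so we may project them at once onto $Z_0,X_1,\dots$. Therefore
$$\langle Z,(z-L)^{-1}O\rangle=s^j\,\frac{c_Z\,R(z)}{(z-z_1)\cdots(z-z_j)}+O(s^{j+1}). \tag{9}$$
Here $z_i=u+1+\#\{l<i:X_l=E^{\otimes r}\}$, and $c_Z=\|E\|^2\prod_l\langle X_l,[K,E]\otimes M\rangle$ has modulus at least $c^j$.

Take $j=a+p$, and the string with $a-1$ letters $E^{\otimes r}$ followed by $p$ letters $G^{\otimes r}$. The denominator in (9) is then $N(z)(z-\omega)^{p+1}$, where $N(z)=\prod_{0<i<a}(z-u-i)$. Newton's interpolation formula for $N$ gives
$$\frac1{(z-\omega)^{p+1}}=\sum_{l=1}^j\frac{N[z_l,\dots,z_j]}{(z-z_1)\cdots(z-z_l)}.$$
The divided differences are at most $a^a$ in modulus, since $|N^{(i)}|/i!\le a^a$ on $[u+1,\omega]$ for every $i$.

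Let $Z_l$ be the string formed with the first $l-1$ letters. Define
$$\ell_{a,p}(s)=\sum_{l=1}^js^{j-l}\frac{N[z_l,\dots,z_j]}{c_{Z_l}}\langle Z_l,\cdot\rangle-s^j\sum_\nu\frac{R_\nu}{(\nu-\omega)^{p+1}}\frac{\langle O^\nu,\cdot\rangle}{\|O^\nu\|^2}.$$
Apply this form to $Q(L)O$. By (9), modulo $s^{j+1}$ the first sum gives $s^j$ times the sum of the residues of $Q(z)R(z)(z-\omega)^{-p-1}$. The second sum removes the residues at the points $\nu$, leaving the residue at $\omega$. The bound on the norm follows from the formula. ◇

**Lemma 2.5.** *With $\eta=(\log m)^{-4}$ we have*
$$\max_{|s|=\eta}\|P_m(v+sg^*)\|\ge e^{-C\varepsilon_md_m}.$$

**Proof.** For the second sequence take $a=\lfloor m/\log m\rfloor$, $p=0$ and $Q=z^m$. Lemma 2.4 and Cauchy's estimate give
$$\max_{|s|=\eta}\|L^mO\|\ge(\eta/C)^aa^{-a}\omega^m|R(\omega)|\ge\Big(\frac m{e\log m}\Big)^me^{-C\varepsilon_mm}.$$

For the first sequence put $k=\pi m/\log m$. Given $x_1,\dots,x_m\in[0,1]$, let
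$$a_i=a_0+\lfloor kx_i\rfloor,\qquad\omega_i=u+a_i\ge kx_i,\qquad p_i=\#\{l<i:a_l=a_i\},$$
and let $D=\sum(a_i+p_i)$. The determinant of the $m$ forms $\ell_{a_i,p_i}(s)$, evaluated on $O,L^2O,\dots,L^{2m-2}O$, equals $s^D(\mathcal V+O(s))$.

The leading coefficient $\mathcal V$ is a confluent Vandermonde determinant in the variable $z^2$, multiplied by $\prod R(\omega_i)(2\omega_i)^{p_i}$. Thus
$$|\mathcal V|=\prod_i|R(\omega_i)|\prod_{i<l}(\omega_i+\omega_l)\max(|a_i-a_l|,1).$$
We have $a_i\le m$ for large $m$. The inequalities of Cauchy and Hadamard therefore give
$$\log\max_{|s|=\eta}\|w_m\|\ge\log|\mathcal V|-\log m\sum_ia_i-D\log(C/\eta). \tag{10}$$

We average (10) over independent $x_i$ distributed as $U|\cos\Theta|$, where $U$ is uniform on $[0,1]$ and $\Theta$ is an independent uniform angle. This is the Ullman distribution of weighted potential theory ([SaT], IV.5), folded onto $[0,1]$. Its density is $\frac2\pi\operatorname{arccosh}(1/x)$ and its mean is $1/\pi$.

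The average of $\log|x-U\cos\Theta|$ over $\Theta$ is $\log(U/2)$, plus $\operatorname{arccosh}(|x|/U)$ when $U<|x|$. Averaging over $U$ gives $\pi|x|/2-1-\log2$ for $|x|\le1$. Hence
$$\mathbf E\log|x_1^2-x_2^2|=-1-2\log2 .$$

The density is square integrable, so $x_1-x_2$ has a bounded density. It follows that $\mathbf P(a_1=a_2)=O(1/k)$ and
$$\mathbf E\log\max(|a_1-a_2|,1)\ge\mathbf E\log(k|x_1-x_2|)-O(k^{-1}\log k).$$
The three terms of (10) thus satisfy
$$\mathbf E\log|\mathcal V|\ge m^2\Big(\log\frac k2-\frac12\Big)-O(m\log^2m),$$
$$\log m\;\mathbf E\sum a_i\le m^2+O(m\log m),\qquad\mathbf ED=O(m^2/\log m).$$
So the left side of (10) is at least $m^2(\log\frac k2-\frac32)-C\varepsilon_mm^2$. On the other hand, Stirling's formula gives
$$\log\Xi_m=m^2\Big(\log\frac k2-\frac32\Big)+O(m\log m).\qquad ◇$$

### e) Propagation to real couplings.

The upper bound holds only in a strip that shrinks with $m$. Crossing a short length of this strip multiplies the error $\varepsilon_m$ by a small power of $\log m$, and the product still tends to zero.

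Put $\kappa=c_1g_0/400$ and $m_j=\lfloor e^{\sqrt j}\rfloor$. Note that $m_{j+1}/m_j\to1$.

**Proposition 2.6.** *For almost every $h\in V$ with $\|h-v\|<\kappa$, we have $\|P_m(h)\|^{1/d_m}\to W(h)$ along the sequence $m=m_j$.*

**Proof.** By lemma 2.5, some homogeneous part $P^{(D)}$ of the polynomial $g\mapsto P_m(v+g)$ satisfies
$$\eta^D\|P^{(D)}(g^*)\|\ge e^{-C\varepsilon_md_m}.$$
Apply the Bernstein–Remez lemma to $P^{(D)}$ on the ball $\|g\|\le g_0$, with $\delta=(\log m)^{-3}$. Outside a set of volume $C\delta$, Cauchy's estimate gives
$$\max_{|s|=1/\log m}\|P_m(v+sg)\|\ge(\eta/\delta)^D\|P^{(D)}(g)\|\ge e^{-C\varepsilon_md_m}. \tag{11}$$
The series $\sum_j(\log m_j)^{-3}$ converges. So almost every $g$ satisfies (11) for all large $m=m_j$. Fix such a $g$ and set
$$f(s)=P_m(v+sg)\,W(v+sg)^{-d_m}e^{-C\varepsilon_md_m},$$
with the constant of (8). Then $\|f\|\le1$ for $|s|\le1/2$, $|\operatorname{Im}s|\le\theta$.

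For real $x$, let $-\phi(x)$ be the maximum of $\log\|f\|$ on the disc $|s-x|\le\theta/100$. We have $W=1+O(1/\log m)$ on the circle in (11), so $\phi(0)\le C\varepsilon_md_m$.

Let $|x|\le1/4$ and $|x-x'|\le\theta/100$. The three circles theorem at $x$, with radii $\theta/100$, $\theta/50$ and $\theta$, gives $\phi(x)\le2\phi(x')$. Any $x$ with $|x|\le c_1/400$ is reached from $0$ in at most $1+T/4$ such steps. Therefore
$$\phi(x)\le C(\log m)^{1/4}\varepsilon_md_m .$$

Compose $f$ with a norming linear form at a point where $\phi(x)$ is attained. Apply Cartan's lemma there, with $R=\theta/10$ and $H=(\log m)^{1/4}$. Using $O(1/\theta)$ points $x$, we get
$$\log\|f(s)\|\ge-C(\log m)^{1/2}\varepsilon_md_m=o(d_m)$$
for real $s$ with $|s|\le c_1/400$, outside a set of length $C\exp(-(\log m)^{1/4})$.

These lengths are summable along $m_j$. Together with (8), this proves the conclusion at $v+sg$ for almost every pair $(s,g)$. By Fubini's theorem it holds almost everywhere in the ball of radius $\kappa$. ◇

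### f) From determinants to Lanczos coefficients.

For compactly supported measures, extremal growth of $b_1\cdots b_n$ is known to force convergence of $b_n$ in the mean ([Sim]). We prove an analogue in which (7) replaces the compactness of the support.

Fix $h$ as in proposition 2.6, and let $m\to\infty$ along the sequence $(m_j)$. By (1), $b_1,\dots,b_{2m-2}$ are positive. For $j\le 2m-2$ the function
$$f_j(t)=\langle O_j,e^{tL}O\rangle=B_jt^j/j!+\cdots$$
vanishes to order $j$. By (7) and Schwarz's lemma, uniformly in $j$,
$$|f_j(\rho\arctan\zeta)|\le e^{o(m)}|\zeta|^j\qquad(|\zeta|\le1-1/\log m). \tag{12}$$
Put
$$x_i=\frac{\rho b_i}i,\qquad y_j=\sum_{i\le j}\log x_i=\log\frac{B_j\rho^j}{j!}.$$
Letting $\zeta\to0$ in (12) gives $y_j\le o(m)$. Proposition 2.6 and (1) give $\sum_{j<m}y_{2j}\ge-o(m^2)$. So there is $\delta_m\to0$ such that all even $j<2m$, with at most $\delta_mm$ exceptions, satisfy $y_j\ge-\delta_mm$. We call these indices *good*.

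**Lemma 2.7.** *Let $S_j=b_1^2+\dots+b_j^2$. For fixed $\delta>0$, uniformly over good $j\ge\delta m$,*
$$\rho^2S_j\le(1+o(1))\,j^3/3 .$$

**Proof.** The number $\langle O_j,L^{j+2l}O\rangle$ is a sum of non-negative weights over nearest neighbour paths from $0$ to $j$. Keep only the paths that cross each edge $(i-1,i)$, $i\le j$, exactly $2l_i+1$ consecutive times. This gives
$$\langle O_j,L^{j+2l}O\rangle\ge B_j\sum_{l_1+\dots+l_j=l}\prod_ib_i^{2l_i}\ge B_j\frac{S_j^l}{l!}.$$
Fix a small $\tau>0$, and keep one term of the Taylor series of $f_j(\rho\tau)$. We use (12), the goodness of $j$, and $(j+2l)!\le j!(j+2l)^{2l}$. We obtain
$$\frac1{l!}\Big(\frac{\rho^2S_j\tau^2}{(j+2l)^2}\Big)^l\le e^{o(m)}\Big(\frac{\tan\tau}\tau\Big)^j .$$
Choose $l=\lfloor j\tau^2/3\rfloor$ and take $l$-th roots. Then
$$\frac{3\rho^2S_j}{j^3}\le(1+o(1))\,\frac1e\Big(1+\frac{2\tau^2}3\Big)^2\Big(\frac{\tan\tau}\tau\Big)^{3/\tau^2}.$$
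The expression that multiplies $1+o(1)$ tends to $1$ as $\tau\to0$. ◇

**Proof of theorem 1.** Put $N_j=\sum_{i\le j}i^2(x_i^2-1)$. The sums $S_j$ increase, and the gaps between good indices are $o(m)$. So lemma 2.7 gives
$$-j^3\le N_j\le o(m^3)\qquad\text{for all }j\le3m/2 .$$
Fix $0<\delta<1/4$. Let $j_0=\lfloor\delta m\rfloor$, and choose a good $j_1\in[m,3m/2]$. Summation by parts against the decreasing weights $i^{-2}$ gives
$$\sum_{j_0<i\le j_1}(x_i^2-1)\le j_0+o(m).$$
We also have
$$\sum_{j_0<i\le j_1}\log x_i=y_{j_1}-y_{j_0}\ge-o(m).$$
Since $(x-1)^2\le x^2-1-2\log x$, we conclude that
$$\sum_{m/4<i\le m}(x_i-1)^2\le\delta m+o(m).$$
As $\delta$ is arbitrary, this sum is $o(m)$.

In this range of $i$ we have $\rho=(1+o(1))(\log i)/A$. Given a large $n$, take for $m$ the first term of the sequence with $m\ge n$, so that $m\sim n$. Then
$$\sum_{n/2<i\le n}\Big(\frac{\log i}i\,b_i-A\Big)^2=o(n).$$
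Summing over dyadic blocks proves the convergence in quadratic mean. This implies convergence along a set of density one.

Finally choose a good $j>n$ with $j-n=o(m)$. By lemma 2.7, $\sum_{n<i\le j}x_i^2\le Cm$. The inequality of arithmetic and geometric means gives
$$y_j-y_n\le\frac{j-n}2\log\frac{Cm}{j-n}=o(m).$$
Hence $y_n=o(n)$, which is the assertion about $(b_1\cdots b_n)^{1/n}$. ◇

### g) Proof of the corollary.

Take $q=2$, $r=1$ and $v=B\cdot\sigma$. The operator $L$ depends on $h$ only through the surjective linear map $h\mapsto(J,B)$. So theorem 1 applies almost everywhere in an open neighborhood of each point $(0,B)$ with $B\ne0$. By rotation and scaling, this neighborhood contains a ball of radius $c|B|$. Countably many such balls cover the cone $\|J\|<c|B|$, and there are countably many Pauli strings. ◇

## 3) Proof of the other theorems.

### a) Theorem 2.

Proposition 2.6 for the second sequence gives the asymptotics of $\|L^nO\|^{1/n}$ along $(m_j)$. This quantity increases with $n$, by Jensen's inequality for $\mu$. Since $m_{j+1}/m_j\to1$, the asymptotics hold along all integers.

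Markov's inequality for the moment of order $2n$, with $n=\lfloor\omega\log\omega/W\rfloor$, gives
$$\mu([\omega,\infty))\le\exp\big(-(2-o(1))\,\omega\log\omega/W\big).$$

For the lower bound put $\omega_n=nW/\log n$. We know that
$$\int(\omega/\omega_n)^{2n}d\mu=e^{-2n+o(n)}.$$
The upper bound gives $\mu([x\omega_n,\infty))\le e^{-(2-o(1))nx}$, uniformly for $x\ge1/10$. The function $xe^{-x}$ has a strict maximum at $1$. So for fixed small $\delta>0$, the region $|\omega|/\omega_n\notin[1-\delta,1+\delta]$ contributes an exponentially small fraction of the integral. By the symmetry of $\mu$,
$$\mu([(1-\delta)\omega_n,\infty))\ge(1+\delta)^{-2n}e^{-2n-o(n)}.$$
Since $\omega_{n+1}/\omega_n\to1$ and $\delta$ is arbitrary, the theorem follows. ◇

### b) Theorem 3.

Use (2) and (3) with $v=0$ and $g=h$. Since $\operatorname{width}(tH_\Lambda)\le|\operatorname{Re}t|\,(|\Lambda|W/r+C)$, we get
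$$\|e^{tL}O\|\le\exp\big(C|t|e^{W|\operatorname{Re}t|}\big).$$
If $W=0$, replace it by an arbitrary positive number. Cauchy's estimate on $|t|=\beta/W$ gives the bound on $\|L^mO\|$.

The displayed inequality also implies (7), as in the proof of lemma 2.3, and hence (12). Letting $\zeta\to0$ with $j=m$ gives $B_m\le m!\,\rho^{-m}e^{o(m)}$, which is the bound on the Lanczos coefficients. ◇
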